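\documentclass[11pt,a4paper,reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[teo]{Remark}
\numberwithin{equation}{section}

\def\SS{{\mathbb S}}
\def\RR{{\mathbb R}}
\def\Ric{{\mathrm{Ric}}}

\title[Symmetry for weighted isoperimetric and Sobolev inequalities]
{On the sharp symmetry range of weighted isoperimetric and Caffarelli--Kohn--Nirenberg inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in every dimension $d\geq2$, all the exponents $k>1-d$, $l>-d$ for which balls centered at the origin are isoperimetric in $\RR^d$ with perimeter density $|x|^k$ and volume density $|x|^l$. This proves a conjecture of Alvino, Brock, Chiacchio, Mercaldo and Posteraro. As a consequence we find, for every $1<p<\infty$, the exact range in which the extremals of the $L^p$ Caffarelli--Kohn--Nirenberg inequality are radial. It is the range predicted by Caldiroli and Musina, and established for $p=2$ by Dolbeault, Esteban and Loss.
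\end{abstract}

\maketitle

\centerline{\bf AMS subject classification: 49Q20, 26D10, 46E35, 53C24}

\section{Introduction}

A set $E\subset\RR^d$, $d\geq 2$, is called {\em isoperimetric} for the exponents $k>1-d$ and $l>-d$ if it minimizes
$$
\int_{\partial E}|x|^k\,d\mathcal H^{d-1}\qquad\text{among all sets with the same value of}\qquad\int_E|x|^l\,dx\,.
$$
The coordinate $t=\log|x|$ identifies $\RR^d\setminus\{0\}$ conformally with the cylinder $\RR\times\SS^n$, where $n=d-1$. The two integrals become
\begin{equation}\label{PV}
P(E)\,=\,\int_{\partial^* E}e^{At}\,,\qquad V(E)\,=\,\int_E e^{Bt}\,,
\end{equation}
with $A=k+d-1$ and $B=l+d$. We consider~\eqref{PV} for sets of locally finite perimeter in any Riemannian product $\RR\times\Sigma$ with $\Sigma$ closed. Here $\partial^*E$ is the reduced boundary, and {\em all volumes and areas are divided by the volume of $\Sigma$}. With this convention the half--cylinders $\{t<t_0\}$, which correspond to centered balls, satisfy $P=(BV)^{A/B}$. Throughout the paper, $\gamma=B-A$.

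Our purpose is to decide when centered balls are isoperimetric, and to deduce the solution of the symmetry problem for the extremals of the $L^p$ Caffarelli--Kohn--Nirenberg inequalities.

Two conditions are necessary. If $n\gamma>A$, then sets drifting to infinity do better than centered balls. If $A\gamma>n$, then centered balls are unstable. It was conjectured by D\'iaz, Harman, Howe and Thompson~\cite{dhht} in the plane, and by Alvino, Brock, Chiacchio, Mercaldo and Posteraro~\cite{abcmp} in all dimensions, that there is no further obstruction. This is known when $\gamma\leq0$ and when $k\leq0$ (see~\cite{howe,abcmp}). For $k>0$ and $d\geq3$, it is proved in~\cite{abcmp} under the stronger assumption $A\gamma\leq n^2B/((n+1)A)$. The planar case was settled by McGillivray~\cite{mcg}. To our knowledge, the conjecture has remained open in every dimension $d\geq3$.

Our approach has a parallel in the study of conformal gradient solitons by Catino, Mantegazza and Mazzieri~\cite{cmm}, which revisits a theorem of Tashiro~\cite{tashiro}. There, the condition that $\nabla^2f$ be a multiple of the metric is reduced to a first order ODE, which says that the warping function of the metric is proportional to $f'$. The classification then follows by examining how the profile can end. In our problem, the normal of a symmetric minimizer defines a potential $f$ on the sphere. Without weights $f$ is a soliton potential, and this accounts for the translated balls. With weights it is not, but its defect from the soliton equation still satisfies a first order linear ODE. After an explicit correction this ODE has a source term with a sign, and we can exclude every possible ending of a nontrivial profile.

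We prove the following theorem.

\begin{teo}\label{main}
Let $(\Sigma^n,g)$ be a closed connected manifold with $n\geq2$ and $\Ric\geq(n-1)g$, or let $\Sigma=\SS^1$. Let $A,B>0$ and $\gamma=B-A$.
\begin{itemize}
\item[(1)] If
\begin{equation}\label{cond}
n\gamma\,\leq\,A\qquad\text{and}\qquad A\gamma\,\leq\,n\,,
\end{equation}
then every $E\subset\RR\times\Sigma$ with $0<V(E)<\infty$ satisfies
\begin{equation}\label{iso}
P(E)\,\geq\,\big(B\,V(E)\big)^{A/B}.
\end{equation}
\item[(1')] If moreover $(A,B)\neq(n,n+1)$, then equality holds only when $E$ is a half--cylinder $\{t<t_0\}$, up to a null set.
\smallskip
\item[(2)] If $\Sigma=\SS^n$ and~\eqref{cond} fails, then~\eqref{iso} fails for some $E$.
\end{itemize}
In particular, centered balls are isoperimetric in $\RR^d$ if and only if
$$
(d-1)\,l\,\leq\,d\,k\qquad\text{and}\qquad(k+d-1)(l+1-k)\,\leq\,d-1\,,
$$
and then they are the only isoperimetric sets, unless $k=l=0$.
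\end{teo}

The case $A=n\gamma$ describes cones without density, which were treated by Morgan and Ritor\'e~\cite{morrit}. The scheme of symmetrizing a minimizer and following its generating curve is that of Chambers~\cite{chambers} and of~\cite{bbclt}. What is new is the monotonicity formula~\eqref{F} and its use.

Section~\ref{s_proof} contains the proof of Theorem~\ref{main}. In Section~\ref{s_ckn} we apply it to the Caffarelli--Kohn--Nirenberg inequality~\cite{ckn}
\begin{equation}\label{CKN}
C\,\Big(\int_{\RR^d}|x|^{-bq}|u|^q\,dx\Big)^{p/q}\,\leq\,\int_{\RR^d}|x|^{-ap}|\nabla u|^p\,dx\,.
\end{equation}
We show that its best constant is attained by a radial function exactly when
\begin{equation}\label{CM}
\Big(\frac{d-p}{p}-a\Big)^2\,\leq\,(d-1)\Big(\frac1{q-p}-\frac1{q+p'}\Big)\,,\qquad p'=\frac p{p-1}\,,
\end{equation}
and we find all the extremals in this range (see Theorem~\ref{teoCKN}).

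\section{Proof of Theorem~\ref{main}}\label{s_proof}

We begin with the known statement (2). If $n\gamma>A$, consider geodesic balls with $V=1$ centered at height $t\to+\infty$. Their radius is comparable to $e^{-Bt/(n+1)}$, so $P$ is comparable to $e^{(A-n\gamma)t/(n+1)}$ and tends to zero. If $A\gamma>n$, take $Y$ on $\SS^n$ with $\Delta Y=-nY$ and $\int Y^2=1$. For $E=\{t<\varepsilon Y\}$ one finds
$$
P(E)-\big(BV(E)\big)^{A/B}\,=\,\tfrac12(n-A\gamma)\,\varepsilon^2+o(\varepsilon^2)\,,
$$
which is negative for small $\varepsilon$.

From now on we assume~\eqref{cond}, and we only consider sets with $P$ and $V$ finite. We write $\nu=(\nu_t,\nu_\Sigma)$ for the outer unit normal.

\medskip

{\bf Reduction to $A\gamma=n$.}
For $x\in\Sigma$, let $\tau(x)\in[-\infty,+\infty]$ be the essential supremum of $\{t:(t,x)\in E\}$. For almost every $x$, this slice has finite weighted measure and finitely many boundary points in $[0,\infty)$, so $\tau(x)<+\infty$. Slicing along the lines $\RR\times\{x\}$ gives
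\begin{equation}\label{vert}
A\int_Ee^{At}\,\leq\,\int_\Sigma e^{A\tau}\,\leq\,\int_{\partial^*E}e^{At}|\nu_t|\,\leq\,P(E)\,,\qquad BV(E)\,\leq\,\int_\Sigma e^{B\tau}\,.
\end{equation}
If $\nu_\Sigma=0$ almost everywhere, then $E$ is the product of a subset of $\RR$ with $\Sigma$, and $\tau$ is constant. By~\eqref{vert}, such a set can give equality in~\eqref{iso} only if it is a half--cylinder. When $\gamma\leq0$, statements (1) and (1') follow from this observation, from~\eqref{vert} and from Jensen's inequality.

Let then $\gamma>0$. Set $\kappa=\sqrt{n/(A\gamma)}\geq1$ and $\widetilde E=\{(t,x):(\kappa t,x)\in E\}$. We have
$$
BV(E)\,=\,\kappa B\int_{\widetilde E}e^{\kappa Bt}\,,\qquad
P(E)\,=\,\int_{\partial^*\widetilde E}e^{\kappa At}\sqrt{\nu_t^2+\kappa^2|\nu_\Sigma|^2}\,\geq\,\int_{\partial^*\widetilde E}e^{\kappa At}\,.
$$
The pair $(\kappa A,\kappa B)$ satisfies~\eqref{cond}, with equality in the second condition, and~\eqref{iso} for this pair implies~\eqref{iso} for $(A,B)$. If $\kappa>1$, equality forces $\nu_\Sigma=0$, which gives (1'). It is therefore enough to treat the case
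\begin{equation}\label{threshold}
A\gamma\,=\,n\,,\qquad 0<\gamma\leq1\,.
\end{equation}

\medskip

{\bf Symmetrization.}
Let $\theta\in[0,\pi]$ be the distance from the north pole of $\SS^n$, and let $v(t)\in[0,1]$ be the normalized volume of the slice of $E$ at height $t$. Let $E^*\subset\RR\times\SS^n$ be the set whose slice at height $t$ is the cap about the north pole with normalized volume $v(t)$. Then
\begin{equation}\label{symm}
V(E^*)\,=\,V(E)\,,\qquad P(E^*)\,\leq\,P(E)\,.
\end{equation}
For $\Sigma=\SS^n$, and in particular for $n=1$, this is the perimeter inequality under spherical symmetrization, which holds over every Borel set of radii~\cite{cps}.

For general $\Sigma$ and $n\geq2$ we recall the standard argument (compare~\cite{ros}). Let $I(v)$ be the normalized boundary area of a cap with normalized volume $v$; it is continuous on $[0,1]$. Project to $\RR$ the area measure of $\partial^*E$, weighted by $|\nu_t|$ or by $|\nu_\Sigma|$. The first projection dominates $|Dv|$. The second dominates $I(v)\,dt$, by the coarea formula and the L\'evy--Gromov inequality~\cite{gromov}, according to which a subset of $\Sigma$ with normalized volume $v$ has normalized perimeter at least $I(v)$. Hence
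$$
P(E)\,\geq\,\int_\RR e^{At}\,d\big|(Dv,I(v)\,dt)\big|\,.
$$
If $v$ is smooth with values in $(0,1)$, the right hand side equals $P(E^*)$. In general, apply this to $v_\varepsilon=\varepsilon+(1-2\varepsilon)\,\eta_\varepsilon*v$, where $\eta_\varepsilon$ is a mollifier. Since $I(v_\varepsilon)-\eta_\varepsilon*I(v)\to0$ in $L^1_{\rm loc}$, Jensen's inequality and the lower semicontinuity of the perimeter over bounded intervals give~\eqref{symm}.

If $\gamma=1$ in~\eqref{threshold}, then $(A,B)=(n,n+1)$, and~\eqref{iso} for $E^*$ is the Euclidean isoperimetric inequality. So we assume $\gamma<1$, that is,
$$
M\,:=\,A-n\gamma\,>\,0\,.
$$
Let $\sigma=A/B\in(0,1)$, and let $S\leq1$ be the infimum of $P/(BV)^\sigma$ on $\RR\times\SS^n$. We will show that $S$ is attained, and that every minimizer with $E=E^*$ is a half--cylinder. By~\eqref{symm}, this proves (1). It also proves (1'), because $E$ is a half--cylinder whenever $E^*$ is.

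\medskip

{\bf Existence and regularity of a minimizer.}
Translations in $t$ preserve the quotient, so there is a minimizing sequence with $BV=1$ and $P\leq2$. On the slab $Z_j=(j,j+1)\times\SS^n$, the Sobolev inequality for $BV$ functions and~\eqref{vert} give $|E\cap Z_j|^{n/(n+1)}\leq Ce^{-Aj}P(E)$. Thus, along the sequence,
$$
V(E\cap Z_j)\,\leq\,C\min\big\{e^{Bj},\,e^{-Mj/n}\big\}\qquad\text{for all }j\in\mathbb Z\,.
$$
No volume escapes at either end, and a minimizer exists by local compactness and lower semicontinuity. In particular, $S>0$ by~\eqref{vert}. Fix any minimizer $E=E^*$, translated so that $BV(E)=1$.

The set $E$ is bounded from above. Indeed, let $m(t)=BV\big(E\cap((t,\infty)\times\SS^n)\big)$, so that $m'=-Be^{Bt}v$. For almost every $t$, cutting $E$ at height $t$ produces two sets whose perimeters add up to $S+2e^{At}v(t)$. By the definition of $S$, for almost every large $t$,
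$$
-\tfrac2B\,e^{-\gamma t}\,m'\,\geq\,S\big(m^\sigma+(1-m)^\sigma-1\big)\,\geq\,\tfrac S2\,m^\sigma\,.
$$
Since $\sigma<1$, the function $m$ vanishes at a finite height.

We now use the regularity theory for isoperimetric sets with smooth positive densities (see~\cite{morgan} and~\cite[Part III]{maggi}). After a change on a null set, $\partial E$ is a smooth hypersurface outside a closed set of Hausdorff dimension at most $n-7$, which is empty for $n\leq6$. Tangent cones are area minimizing, and a point is regular if one of its tangent cones is a half--space.

Our set is $O(n)$--invariant, and the orbits off the two axes $\{\theta=0\}$ and $\{\theta=\pi\}$ have dimension $n-1$. Hence a singular point would lie on an axis. The boundary of a tangent cone there is a union of circular cones about the axis, and the only such cone which is minimal is the hyperplane. Therefore $\partial E$ is smooth.

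\medskip

{\bf The generating curve.}
Let $t_0$ be the maximum of $t$ on $\overline E$. Since the slices are caps, it is attained on the axis $\theta=0$. Starting from that point, parametrize the generating curve of $\partial E$ by arclength $s\in(0,L)$, for as long as it stays in the strip $0<\theta<\pi$. We write
$$
\dot t\,=\,-\sin\varphi\,,\qquad\dot\theta\,=\,\cos\varphi\,,\qquad\nu\,=\,\cos\varphi\,\partial_t+\sin\varphi\,\partial_\theta\,,\qquad\varphi(0)=0\,.
$$
The characteristic function of $E$ is nonincreasing in $\theta$. Hence $\sin\varphi\geq0$, and $\varphi$ stays in $[0,\pi]$. Set
$$
y\,=\,\sin\varphi\cot\theta\,,\qquad\delta\,=\,\dot\varphi-y\,.
$$
If $L<\infty$, the curve ends on an axis. Near a point of an axis, $\partial E$ is the graph of a smooth rotationally symmetric function over a small cap. So $\delta$ is bounded near $s=0$, and also near $s=L$ when $L<\infty$.

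The mean curvature of $\partial E$ is $\dot\varphi+(n-1)y$. Since $E$ minimizes $P-S(BV)^\sigma$, the first variation gives
\begin{equation}\label{EL}
\dot\varphi+(n-1)\,y+A\cos\varphi\,=\,\lambda\,e^{\gamma t}\,,\qquad\lambda=SA>0\,.
\end{equation}

\begin{rem}
Where $\cos\varphi>0$, define a function $f(\theta)$ on the sphere by $f'=\sin\varphi$. Then $f''=\dot\varphi$, and
$$
\delta\,=\,f''-f'\cot\theta\,=\,\sin\theta\,\big(f'/\sin\theta\big)'\,.
$$
For $n\geq2$, this is the difference between the two eigenvalues of $\nabla^2f$. Thus $\delta\equiv0$ is exactly the ODE to which the conformal gradient soliton equation is reduced in~\cite{cmm}.
\end{rem}

The left hand side of~\eqref{EL} equals $\delta+ny+A\cos\varphi$, and a direct computation gives $\dot y=\cos\varphi\,(\delta\cot\theta-\sin\varphi)$. Differentiating~\eqref{EL}, we get
$$
\dot\delta+n\cos\varphi\,(\delta\cot\theta-\sin\varphi)-A\sin\varphi\,(\delta+y)\,=\,-\gamma\sin\varphi\,(\delta+ny+A\cos\varphi)\,.
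$$
The terms in $\sin\varphi\cos\varphi$ cancel because $A\gamma=n$. We are left with
\begin{equation}\label{delta}
\dot\delta+n\cos\varphi\cot\theta\;\delta\,=\,(A-\gamma)\sin\varphi\;\delta+M\,y\sin\varphi\,.
\end{equation}
Equivalently,
\begin{equation}\label{Q}
Q\,:=\,e^{(A-\gamma)t}\sin^n\theta\;\delta\qquad\text{satisfies}\qquad\dot Q\,=\,M\,e^{(A-\gamma)t}\sin^{n-1}\theta\,\cos\theta\,\sin^2\varphi\,.
\end{equation}
This is an identity of Kazdan--Warner type, and its right hand side changes sign at the equator. To remove the change of sign we introduce, for $0\leq\varphi\leq\pi/2$,
$$
\psi(\varphi)\,=\,\frac{M}{\sin^n\varphi}\int_0^\varphi\sin^{n+1}z\,dz\,,\qquad
c(\varphi)\,=\,(n-1)\gamma\sin\varphi+n\,\psi(\varphi)\cot\varphi\,.
$$
(For $n=1$, this correction corresponds to a change of variables used by Sabatini~\cite{sabatini} for Li\'enard equations.) Both functions are smooth, vanish at $0$, and are positive on $(0,\pi/2)$. Moreover,
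$$
\psi'\,=\,M\sin\varphi-n\psi\cot\varphi\,=\,(A-\gamma)\sin\varphi-c\,.
$$
Using $\dot\varphi=\delta+y$, we find that along the curve
$$
\dot\psi+n\cos\varphi\cot\theta\;\psi\,=\,\psi'\,\delta+M\,y\sin\varphi\,.
$$
Subtracting this from~\eqref{delta}, we see that
\begin{equation}\label{F}
F\,:=\,\sin^n\theta\,\big(\delta-\psi(\varphi)\big)\qquad\text{satisfies}\qquad\dot F\,=\,c\,F+c\,\psi\,\sin^n\theta\,,\qquad F(0)=0\,.
\end{equation}
Consequently, on any initial interval where $\varphi\leq\pi/2$, the function $F$ is nonnegative and nondecreasing. It is positive as soon as $\varphi$ has taken a nonzero value.

We claim that $\varphi\equiv0$. If not, one of the following cases occurs.

\medskip

{\bf Case 1: $\varphi<\pi/2$ everywhere and $L<\infty$.}
As $s\to L$, we have $\sin\theta\to0$, while $\delta$ and $\psi$ stay bounded. Hence $F\to0$. This is impossible, since $F$ is nondecreasing and somewhere positive.

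\medskip

{\bf Case 2: $\varphi<\pi/2$ everywhere, $L=\infty$ and $n\geq2$.}
The angle $\theta$ increases to $\theta_\infty=\int_0^\infty\cos\varphi\,ds\leq\pi$. From $\sin\varphi\geq1-\cos\varphi$ we get $t(s)\leq t_0+\pi-s$. So $\cos\varphi$ and $e^{\gamma t}$ are integrable on $(0,\infty)$, whereas $\sin\varphi$ is not.

If $\theta_\infty\leq\pi/2$, then $y\geq0$ and $\dot\varphi\geq\delta\geq F$, which is eventually bounded below by a positive constant. If $\theta_\infty>\pi/2$, then $-y\geq\varepsilon\sin\varphi$ for some $\varepsilon>0$ and all large $s$, while $\dot\varphi+(n-1)y$ is integrable by~\eqref{EL}. In both situations $\varphi\to+\infty$, a contradiction.

\medskip

{\bf Case 2': $\varphi<\pi/2$ everywhere, $L=\infty$ and $n=1$.}
Here $A=1/\gamma>1$, and $t\to-\infty$ as in Case~2. By~\eqref{EL}, the function $e^{At}\cos\varphi-\frac\lambda Be^{Bt}$ is constant, and letting $s\to\infty$ shows that it is zero. Then~\eqref{EL} reads $\dot\varphi=\gamma\cos\varphi$, so $\varphi=\gamma\theta$. Since $\cos\varphi=\frac\lambda Be^{\gamma t}\to0$, we obtain $\varphi\to\pi/2$, and
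$$
\beta(s)\,:=\,A\big(\pi-\theta(s)\big)\quad\text{decreases to}\quad\tfrac\pi2\,A(2-A)\,<\,\tfrac\pi2\,.
$$
This means that the complement of $E$ has a corner at $t=-\infty$, which we now cut off.

Choose $s_1$ such that $\beta<\varphi$ on $[s_1,\infty)$. Let $\theta$ range over $(0,2\pi)$ and set $\zeta=A^{-1}e^{A(t+i(\theta-\pi))}$. This map is injective on $\{|\theta-\pi|\leq\pi-\theta(s_1)\}$, and it turns weighted length into Euclidean length. The arc $s\geq s_1$ and its mirror image join the points $\rho\,e^{\pm i\beta(s_1)}$ to $0$, where $\rho=A^{-1}e^{At(s_1)}$. Along them $|\arg\zeta|=\beta$ decreases, and so does ${\rm Re}\,\zeta$, whose derivative is $e^{At}\sin(\beta-\varphi)$. Hence both arcs run inside the triangle with vertices $0$ and $\rho\,e^{\pm i\beta(s_1)}$.

The two sides of this triangle through $0$ lie in $E$, because the slices of $E$ are caps and $\theta(s)$ is increasing. Adding the triangle to $E$ therefore removes at least $2\rho$ from the perimeter, and adds at most $2\rho\sin\beta(s_1)<2\rho$. The volume does not decrease, which contradicts the minimality of $E$.

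\medskip

{\bf Case 3: $\varphi$ reaches $\pi/2$, for the first time at $s_1<L$.}
By~\eqref{F} we have $\delta(s_1)>0$. At points where $\varphi\in[\pi/2,\pi]$, the following hold.
\begin{itemize}
\item[(a)] If $\theta\geq\pi/2$, then $y\leq0$. So~\eqref{EL} gives $\dot\varphi>0$, and $\delta=\dot\varphi-y>0$.
\item[(b)] If $\theta\leq\pi/2$, then $y\geq0$. So $\dot\varphi\geq\delta$, and $\dot Q\geq0$ by~\eqref{Q}.
\end{itemize}
In particular, $\dot\varphi>0$ wherever $\varphi\geq\pi/2$ and $\delta>0$. Let $[s_1,s_2)$ be the maximal interval on which these two inequalities hold. On it $\varphi$ increases and $\theta$ decreases.

If $s_2<L$, then $\delta(s_2)=0$. By (a) we have $\theta<\pi/2$ near $s_2$. By (b), $Q$ is then positive and nondecreasing just before $s_2$, contradicting $Q(s_2)=0$. So $s_2=L$. It follows that $\dot\theta=\cos\varphi$ is eventually bounded above by a negative constant. Thus $L<\infty$ and $\theta\to0$ as $s\to L$. By (b) again, $Q$ is positive and nondecreasing near $L$. On the other hand $Q\to0$, because $t$ and $\delta$ are bounded. This is a contradiction.

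\medskip

We have shown that $\varphi\equiv0$, so $\partial E$ contains $\{t_0\}\times\SS^n$. Then $P(E)\geq e^{At_0}$ and $BV(E)\leq e^{Bt_0}$. Since $S\leq1$, we conclude that $S=1$ and $E=\{t<t_0\}$. Theorem~\ref{main} is proved.

\section{Symmetry of Extremals for Sobolev--Type Inequalities}\label{s_ckn}

Let $\Sigma^n$ be as in Theorem~\ref{main}, let $1<p<q<\infty$ and $\Lambda>0$, and set
\begin{equation}\label{AB}
B\,=\,q\Lambda\,,\qquad A\,=\,\Lambda+\frac B{p'}\,,\qquad\text{so that}\qquad\gamma\,=\,\frac{\Lambda(q-p)}p\,.
\end{equation}
Since $pp'=p+p'$, the two conditions in~\eqref{cond} become
\begin{equation}\label{cond2}
\frac1q\,\geq\,\frac1p-\frac1{n+1}\qquad\text{and}\qquad\Lambda^2\,\leq\,n\,\Big(\frac1{q-p}-\frac1{q+p'}\Big)\,.
\end{equation}
Denote by $\mathcal D$ the space of all $u\in W^{1,p}_{\rm loc}(\RR\times\Sigma)$ for which $\int e^{p\Lambda t}|\nabla u|^p$ and $\int e^{q\Lambda t}|u|^q$ are finite. For $u\in\mathcal D$, let $u^\sharp=u^\sharp(t)$ be the nonnegative nonincreasing function with $V(\{u^\sharp>h\})=V(\{|u|>h\})$ for all $h>0$. Talenti's argument~\cite{talenti} turns Theorem~\ref{main} into a rearrangement inequality.

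\begin{prop}\label{PS}
Assume~\eqref{cond2} and let $u\in\mathcal D$. Then $u^\sharp$ is locally absolutely continuous, tends to zero at $+\infty$, and satisfies
$$
\int_\RR e^{p\Lambda t}\,|(u^\sharp)'|^p\,dt\,\leq\,\int_{\RR\times\Sigma}e^{p\Lambda t}\,|\nabla u|^p\,.
$$
If $(A,B)\neq(n,n+1)$, equality implies $|u|=u^\sharp$.
\end{prop}

\begin{proof}
We may assume $u\geq0$ and $u\not\equiv0$. For $0<h<\operatorname{ess\,sup}u$, let $E_h=\{u>h\}$, and define nonincreasing functions $\omega$ and $G$ by
$$
e^{B\omega(h)}\,=\,BV(E_h)\,,\qquad G(h)\,=\,\int_{E_h}e^{p\Lambda t}|\nabla u|^p\,.
$$
For $h<h'$, the coarea formula, H\"older's inequality and~\eqref{AB} give
$$
\int_h^{h'}P(E_z)\,dz\,=\,\int_{E_h\setminus E_{h'}}e^{At}|\nabla u|\,\leq\,\big(G(h)-G(h')\big)^{1/p}\big(V(E_h)-V(E_{h'})\big)^{1/p'}.
$$
We divide by $h'-h$, let $h'\to h$ and apply Theorem~\ref{main}. For almost every $h$,
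\begin{equation}\label{level}
e^{A\omega}\,\leq\,P(E_h)\,\leq\,|G'|^{1/p}\big(e^{B\omega}|\omega'|\big)^{1/p'}.
\end{equation}
In particular $\omega'\neq0$ almost everywhere.

Now $u^\sharp(t)$ is the length of $\{h:\omega(h)>t\}$. So it tends to zero at $+\infty$, and $-Du^\sharp$ is the image of Lebesgue measure under $\omega$. Since $\omega'\neq0$ almost everywhere, this measure is absolutely continuous, and $|(u^\sharp)'|(\omega(h))=1/|\omega'(h)|$ for almost every $h$. Using~\eqref{level}, we get
$$
\int_\RR e^{p\Lambda t}|(u^\sharp)'|^p\,dt\,=\,\int e^{p\Lambda\omega}|\omega'|^{1-p}\,dh\,\leq\,\int|G'|\,dh\,\leq\,\int_{\RR\times\Sigma}e^{p\Lambda t}|\nabla u|^p\,.
$$
In case of equality, $P(E_h)=e^{A\omega(h)}$ for almost every $h$. By Theorem~\ref{main}\,(1') these sets are half--cylinders, so $u=u^\sharp$.
\end{proof}

\subsection{Caffarelli--Kohn--Nirenberg Inequalities}

Let $\Sigma=\SS^{d-1}$ and
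\begin{equation}\label{range}
1<p<q<\infty\,,\qquad\frac1q\geq\frac1p-\frac1d\,,\qquad\Lambda=\frac{d-p}p-a>0\,,\qquad b=\frac dq-\Lambda\,.
\end{equation}
For $p<d$ this is the usual range $a<(d-p)/p$, $a\leq b<a+1$. Up to the factor $|\SS^{d-1}|$, the integrals in~\eqref{CKN} are the two integrals defining $\mathcal D$, and~\eqref{CM} is the second condition in~\eqref{cond2}. An {\em extremal} is a nonzero function which attains the best constant in~\eqref{CKN} over $\mathcal D$.

The radial problem was solved by Bliss~\cite{bliss}. After the substitution $z=|x|^{-p'\Lambda}$, his theorem reads as follows. Among locally absolutely continuous radial functions vanishing at infinity, the best constant in~\eqref{CKN} is attained exactly by the functions $c\,U(\mu x)$, with $c\neq0$ and $\mu>0$, where
$$
U(x)\,=\,\Big(1+|x|^{\frac{\Lambda(q-p)}{p-1}}\Big)^{-\frac p{q-p}}.
$$

\begin{teo}\label{teoCKN}
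Let $d\geq2$ and assume~\eqref{range}.
\begin{itemize}
\item[(1)] If~\eqref{CM} holds, then $U$ is an extremal for~\eqref{CKN}. Unless $a=b=0$, every extremal has the form $c\,U(\mu x)$.
\smallskip
\item[(2)] If~\eqref{CM} fails, then no radial function is an extremal.
\end{itemize}
\end{teo}

\begin{proof}
(1) By Proposition~\ref{PS}, passing from $u$ to $u^\sharp$ preserves the left hand side of~\eqref{CKN} and does not increase the right hand side. Bliss' theorem then shows that $U$ is an extremal.

The pair $(A,B)=(n,n+1)$ corresponds to $a=b=0$. In all other cases an extremal satisfies $|u|=u^\sharp=c\,U(\mu x)$. This function is positive and continuous, so $u/|u|\in W^{1,p}_{\rm loc}$ takes only the values $\pm1$. It is therefore constant on the connected set $\RR^d\setminus\{0\}$.

(2) This is the instability found by Caldiroli and Musina~\cite{calmus}; we include the short computation. Set $r=|x|^\gamma$ and $D=B/\gamma>1$. Up to constant factors, the two integrals are
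$$
\int\big(u_r^2+\gamma^{-2}r^{-2}|\nabla^{\SS^n}u|^2\big)^{p/2}\,r^{D-1}\qquad\text{and}\qquad\int|u|^q\,r^{D-1}\,,
$$
taken over $(0,\infty)\times\SS^n$. The function $U=(1+r^{p'})^{-p/(q-p)}$ has $U'<0$, and for some $K>0$ it solves
$$
-r^{1-D}\big(r^{D-1}|U'|^{p-2}U'\big)'\,=\,K\,U^{q-1}\,.
$$
Differentiating, we see that $W=U'$ satisfies
\begin{equation}\label{lin}
-(p-1)\,r^{1-D}\big(r^{D-1}|U'|^{p-2}W'\big)'+(D-1)\,r^{-2}|U'|^{p-2}W\,=\,K(q-1)\,U^{q-2}W\,.
\end{equation}
Let $Y$ be a first spherical harmonic and let $\xi\in C^\infty_c(0,\infty)$. The second variation of the quotient at $U$ in the direction $\xi Y$ is a positive multiple of
$$
\int_0^\infty\Big[|U'|^{p-2}\Big((p-1)(\xi')^2+\frac{n\,\xi^2}{\gamma^2r^2}\Big)-K(q-1)\,U^{q-2}\xi^2\Big]\,r^{D-1}\,dr\,.
$$
Take $\xi=\chi W$ with $\chi\in C^\infty_c(0,\infty)$. By~\eqref{lin} and $D-1=A/\gamma$, this equals
$$
\frac{n-A\gamma}{\gamma^2}\int_0^\infty|U'|^p\chi^2\,r^{D-3}\,dr+(p-1)\int_0^\infty|U'|^p(\chi')^2\,r^{D-1}\,dr\,.
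$$
The integral $\int_0^\infty|U'|^pr^{D-3}dr$ is finite, since $U\in\mathcal D$ and the integrand is $O(r^{p'+D-3})$ near zero. Choose cutoff functions with $\chi=1$ on $[1/j,j]$ and $|\chi'|\leq C/r$. As $j\to\infty$, the second term tends to zero. The first has a negative limit, because $A\gamma>n$. So $U$ is not an extremal, and by Bliss' theorem no other radial function is.
\end{proof}

For $a=b=0$ the extremals were found by Aubin~\cite{aubin} and Talenti~\cite{talenti}, and symmetry for $a\geq0$ is due to Horiuchi~\cite{horiuchi}. For $p=2$, symmetry breaking was discovered by Catrina and Wang~\cite{catwang}. In that case equality in~\eqref{CM} defines the curve of Felli and Schneider~\cite{felsch}, which Dolbeault, Esteban and Loss~\cite{del} proved to be sharp. For $p\neq2$, symmetry breaking was studied in~\cite{byewang,calmus}, and the sharpness of~\eqref{CM} was conjectured in~\cite{calmus}. Symmetry was known in parts of this range~\cite{abcmp,circor}, and in the plane~\cite{mcg}. Theorem~\ref{teoCKN} covers the whole range for all $p$ and $d$.

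\begin{rem}
The results of~\cite{del} and~\cite{circor} also classify the positive finite energy solutions of the Euler--Lagrange equation, in their respective ranges. Theorem~\ref{teoCKN} concerns only extremals. On the other hand, the proof of part (1) applies to every cylinder $\RR\times\Sigma$ with $\Ric_\Sigma\geq(n-1)g$.
\end{rem}

\subsection{Closed Manifolds with Positive Ricci Curvature}

Applied to subgraphs, Theorem~\ref{main} gives an inequality on $\Sigma$ itself.

\begin{cor}
Let $\Sigma^n$ be as in Theorem~\ref{main}, with its normalized measure, and let $1<q\leq1+1/n$. Then every positive Lipschitz function $u$ on $\Sigma$ satisfies
$$
\Big(\int_\Sigma u^q\Big)^{1/q}\,\leq\,\int_\Sigma\sqrt{u^2+\frac{q-1}n\,|\nabla u|^2}\,.
$$
If $q<1+1/n$, equality holds only for constants. On $\SS^n$, the coefficient $(q-1)/n$ cannot be lowered.
\end{cor}

\begin{proof}
Take $A=\sqrt{n/(q-1)}$ and $B=qA$, which satisfy~\eqref{cond}. The set $E=\{e^{At}<u\}$ has $BV(E)=\int u^q$ and $P(E)=\int\sqrt{u^2+A^{-2}|\nabla u|^2}$, so Theorem~\ref{main} applies. A smaller positive coefficient corresponds to $A\gamma>n$, and then the subgraphs $\{t<\varepsilon Y\}$ of Section~\ref{s_proof} violate the inequality.
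\end{proof}

This is a counterpart, with linear growth in the gradient, of the subcritical Sobolev inequalities of Bidaut-V\'eron and V\'eron~\cite{bvv} and of Beckner~\cite{beckner}.

\end{document}
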